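\documentclass[12pt]{article}

\usepackage[margin=1.20in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumitem,mathrsfs}
\usepackage[hidelinks]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\ud}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dimH}{\dim_{\mathcal H}}

\begin{document}

\title{\textbf{A Sard theorem for the Monge--Amp\`ere equation and the singular set of optimal transport maps}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $n\geq2$. We prove that the quadratic-cost optimal transport map between smooth, positive, bounded densities on two domains of $\R^n$ is smooth outside a relatively closed set of Hausdorff dimension at most $n-1$, whenever the target has piecewise smooth boundary. Neither domain is assumed convex, and the bound is optimal. The same holds for every smooth nonnegative target density on $\R^n$, regardless of the shape of its support. The proof rests on a quantitative Sard theorem for gradients of nonsmooth convex functions. That theorem also shows that the subdifferential of any convex solution of $\det D^2v=g$, with $g\geq0$ smooth, maps $\{g=0\}$ to a set of dimension at most $n-1$. This gives partial regularity for the $L_p$-Minkowski problem, $p\geq1$, with degenerate data.
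\end{abstract}

\section{Introduction}

Let $n\geq2$, and let $f$ and $g$ be probability densities that vanish outside open sets $\Omega\subset\R^n$ and $\Omega^*\subset\R^n$, respectively. We assume that
\begin{equation}\label{eq:densities}
f,\ 1/f\in L^\infty_{\mathrm{loc}}(\Omega),\qquad 1/g\in L^\infty_{\mathrm{loc}}(\Omega^*),\qquad g\in L^\infty_{\mathrm{loc}}(\R^n).
\end{equation}
By Brenier \cite{Brenier} and McCann \cite{McCann}, there is a convex function $u$ whose gradient $T=Du$ pushes $f\,\ud x$ forward to $g\,\ud y$. This is the optimal transport map for the quadratic cost. We call $x\in\Omega$ regular if $u$ is differentiable in a neighborhood of $x$ that $T$ maps homeomorphically onto an open subset of $\Omega^*$. The other points of $\Omega$ form the singular set $\Sigma$, which is relatively closed. In $\Omega\setminus\Sigma$ the potential is a strictly convex Alexandrov solution of $\det D^2u=f/g(Du)$. Hence $T$ is locally H\"older continuous there, and it is a smooth diffeomorphism onto its image if $f\in C^\infty(\Omega)$ and $g\in C^\infty(\Omega^*)$ \cite{Caf90a,Caf90b,Caf91}.

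\begin{Theorem}\label{thm:transport}
Let $k\in\{2,3,\dots,\infty\}$. Assume \eqref{eq:densities} and one of the following:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\partial\Omega^*$ is contained in a countable union of $C^k$ hypersurfaces;
\item $g\in C^k(\R^n)$ and $\Omega^*=\{g>0\}$.
\end{enumerate}
Then $\dimH\Sigma\leq n-1+\frac1{k+1}$. In particular, for $k=\infty$,
\[
\dimH\Sigma\leq n-1.
\]
If $\Omega$ is bounded and convex, $\Omega^*$ is bounded with $C^k$ boundary, and $f|_\Omega$ and $g|_{\Omega^*}$ lie between positive constants, then the same bound holds for the upper Minkowski dimension of every compact subset of $\Sigma$.
\end{Theorem}

Case (a) with $k=\infty$ includes all smooth domains and all polyhedral domains, and it requires no continuity of the densities. The number $n-1$ cannot be lowered, and in case (b) the bound is attained for every $k$; see Remark~\ref{rem:sharp}.

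Caffarelli \cite{Caf92} proved that $\Sigma$ is empty for a convex target and densities between positive constants on bounded domains. He also showed that $T$ can be discontinuous when the target is not convex. For general domains, Figalli \cite{Figalli} in the plane and Figalli--Kim \cite{FK} in all dimensions proved that $|\Sigma|=0$. De Philippis--Figalli \cite{DF15} extended this to general costs, and Goldman--Otto \cite{GO} found a variational proof. These theorems leave open whether $\Sigma$ has codimension at least one when the data are smooth; see the survey \cite{DF14} for background. Finer information is available in special situations. Yu \cite{Yu} and Figalli \cite{Figalli} described the discontinuities of planar maps. Kitagawa--McCann \cite{KM} and Chen--Liu \cite{ChenLiu} treated targets made of separated pieces. Chen--Li--Liu \cite{CLL} and Mooney--Rakshit \cite{MR} studied classes of nonconvex planar domains. We are not aware of an earlier proof of the bound $n-1$ for general smooth targets.

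The points where a convex function is not differentiable always form a countably $(n-1)$-rectifiable set \cite{AAC}. The difficulty is that $\Sigma$ contains the closure of this set. It also contains every point of differentiability that $T$ sends to $\partial\Omega^*$. We control these points by the following result, in which no equation is assumed.

\begin{Theorem}\label{thm:sard}
Let $u$ be a convex function on an open convex set $U\subset\R^n$, and let $P\in C^k(\R^n)$ with $2\leq k<\infty$. Suppose that for every compact $U'\subset U$ there is a constant $C'$ such that
\begin{equation}\label{eq:sublevel}
\bigl|\{x\in U':|P(Du(x))|\leq\delta\}\bigr|\leq C'\delta\qquad\text{for all }\delta>0.
\end{equation}
Set
\[
Z=\{x\in U: P(y)=0\text{ for some }y\in\partial u(x)\}.
\]
Then for every compact $F\subset Z$ and every $\varepsilon>0$ there is a constant $C$ such that
\[
|F+B_r|\leq Cr^{\frac{k}{k+1}-\varepsilon}\qquad\text{for }0<r<1.
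\]
In particular, $\dimH Z\leq n-1+\frac1{k+1}$.
\end{Theorem}

The $BV$ bound for $Du$ alone gives $|F+B_r|\leq Cr^{1/2}$ (take $\eta=r^{1/2}$ in Lemma~\ref{lem:bv}). To do better, we follow the curve traced by $Du$ along a line and compare it with its inscribed dyadic polygons. If the curve were straight, $P$ would be nearly a polynomial along it, and so would oscillate only a few times. As the line moves parallel to itself, each point of each polygon is again given by the gradient of a convex function. An estimate for pairs of convex functions (Lemma~\ref{lem:crossing}) then shows that, on an average line, only polylogarithmically many refinements of a short edge change $P$ appreciably. The same estimate handles the parts of $Z$ that are too thin to be detected by lines.

Theorem~\ref{thm:sard} also applies to Monge--Amp\`ere equations with vanishing right-hand side. The model is the obstacle problem
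\begin{equation}\label{eq:obstacle}
\det D^2v=g\,v^q\chi_{\{v>0\}},\qquad v\geq0,
\end{equation}
which for $q=p-1>0$ is the local form of the $L_p$-Minkowski problem \cite{CW}. For positive $g$, its regularity theory was developed by Savin \cite{Savin}, Huang--Tang--Wang \cite{HTW} and Jin--Tu--Xiong \cite{JTX}, among others. Jin--Mooney--Sen--Tu--Xiong \cite{JMSTX} recently completed the theory at strictly convex free boundary points. In those works the equation degenerates only on a set where $v$ is constant, and the Legendre transform of $v$ has a corresponding point singularity. Our starting point was to ask what replaces this point when the degeneracy set is arbitrary, for example when $g$ is allowed to vanish in \eqref{eq:obstacle}. We write $\mathscr M_v(E)=|\partial v(E)|$, and we denote by $\mathbf h_K$ and $S_K$ the support function and the surface-area measure of a convex body $K$.

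\begin{Theorem}\label{thm:degenerate}
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $v$ be convex on a convex domain $D\subset\R^n$. Suppose that $\mathscr M_v\leq g\,\ud y$, where $0\leq g\in C^k(D)$ and $k\in\{2,3,\dots,\infty\}$. Then $\partial v(F)$ has upper Minkowski dimension at most $n-1+\frac1{k+1}$ for every compact $F\subset\{g=0\}$.
\item Let $p\geq1$ and $0\leq g\in C^\infty(\mathbb S^n)$. Let $K\subset\R^{n+1}$ be a convex body with $0\in K$ and $\ud S_K=g\,\mathbf h_K^{p-1}\,\ud\theta$. Then $\partial K$ is smooth, with positive Gauss curvature, outside a closed set of Hausdorff dimension at most $n-1$.
\end{enumerate}
\end{Theorem}

If $Dv$ were a $C^{k+1}$ map with Jacobian $g$, part (i) would be Sard's theorem in the sharp form of Federer \cite[3.4.3]{Federer} and Yomdin \cite{Yomdin}, with the same exponent. Here only the Jacobian is controlled by a regular function, and $v$ need not be differentiable.

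Several ingredients of the proof have precedents. Approximation by polynomials at a small scale is Yomdin's method \cite{Yomdin}. The truncation in Lemma~\ref{lem:crossing} is in the spirit of Caffarelli's measure estimate for the classical obstacle problem \cite{Caf81}. Convex functions of the gradient are used in a similar way by De Philippis--M\'esz\'aros--Santambrogio--Velichkov \cite{DMSV}. Our partial Legendre transform is convex in one group of variables and concave in the remaining one, like the support functions of level sets in \cite{JMSTX}, but the monotonicity formula of that paper is not used. We treat only the quadratic cost, and we do not decide whether $\mathcal H^{n-1}(\Sigma)$ is locally finite for smooth domains.

Section~\ref{sec:sard} contains the proof of Theorem~\ref{thm:sard}, which is self-contained. We deduce Theorem~\ref{thm:transport} in Section~\ref{sec:transport} and Theorem~\ref{thm:degenerate} in Section~\ref{sec:degenerate}.

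\section{Proof of the Sard theorem}\label{sec:sard}

We write $x=(z,t)\in\R^{n-1}\times\R$, $Q_s=(-s,s)^n$ and $Q'=(-1,1)^{n-1}$. A dyadic number is an integer power of $2$.

\subsection{Preliminaries on convex functions and polynomials}

The first lemma is the main tool. What matters is that only the first power of $\delta$ appears in the denominator.

\begin{Lemma}\label{lem:crossing}
Let $w_1,w_2$ be convex and $1$-Lipschitz on $\R^{n-1}$, and let $\|p\|_{C^2(\overline{B_1})}\leq\Lambda$. For $h,\delta>0$ and $0<\theta\leq1$, the set of $z\in Q'$ at which
\[
|w_1-w_2|\leq h,\qquad|p(Dw_1)|\leq\delta,\qquad|p(Dw_1)-p(Dw_2)|\geq\theta\delta
\]
has measure at most $C(n,\Lambda)\,h/(\theta^2\delta)$.
\end{Lemma}

\begin{proof}
Let $M$ bound the operator norm of $D^2p$, let $\Psi$ be a primitive of $\psi(s)=\tanh(s/\delta)$, and put
\[
H(y)=\Psi(p(y))+\frac M2|y|^2.
\]
For $a,b\in\overline{B_1}$, both $Dp(a)\cdot(a-b)$ and $Dp(b)\cdot(a-b)$ differ from $p(a)-p(b)$ by at most $\frac M2|a-b|^2$. Since $|\psi|\leq1$, it follows that
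\begin{equation}\label{eq:monotone}
\bigl(DH(a)-DH(b)\bigr)\cdot(a-b)\geq\bigl(\psi(p(a))-\psi(p(b))\bigr)\bigl(p(a)-p(b)\bigr)\geq0.
\end{equation}
Thus $H$ is convex on $\overline{B_1}$, and $|DH|\leq C$ independently of $\delta$.

Set $V_i=DH(Dw_i)$. If $w_i$ is smooth, then $\operatorname{div}V_i=\operatorname{tr}(D^2H(Dw_i)\,D^2w_i)\geq0$. By mollification, $\mu_i=\operatorname{div}V_i$ is a nonnegative measure in general. Fix a nonnegative $\chi\in C_c^\infty(\R^{n-1})$ equal to $1$ on $Q'$. Then $\int\chi\,\ud\mu_i=-\int D\chi\cdot V_i\,\ud z\leq C$. With $\xi=\tanh((w_1-w_2)/h)$, integration by parts gives
\[
\int\chi\,(V_1-V_2)\cdot D\xi\,\ud z=-\int\chi\xi\,\ud(\mu_1-\mu_2)-\int\xi\,(V_1-V_2)\cdot D\chi\,\ud z\leq C.
\]
By \eqref{eq:monotone}, the integrand on the left is nonnegative, and it is at least $c\,\theta^2\delta/h$ on the set in the statement.
\end{proof}

The next bound is known; compare \cite{CDM}.

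\begin{Lemma}\label{lem:bv}
Let $u$ be smooth, convex and $1$-Lipschitz on $\R^n$. For $0<r<1$ and $\eta>0$,
\[
\Bigl|\Bigl\{x\in Q_1:\sup_{B_r(x)}|Du-Du(x)|>\eta\Bigr\}\Bigr|\leq C(n)\frac r\eta.
\]
\end{Lemma}

\begin{proof}
Let $w\geq0$ be $u$ minus its tangent plane at $x$. It is subharmonic, and $w\leq4r\,\partial_\nu w$ on $\partial B_{4r}(x)$ by convexity. Therefore
\[
\sup_{B_r(x)}|Dw|\leq\frac1r\sup_{B_{2r}(x)}w\leq\frac C{r^n}\int_{\partial B_{4r}(x)}w\leq\frac{C}{r^{n-1}}\int_{B_{4r}(x)}\Delta u.
\]
The integral of the last expression over $x\in Q_1$ is at most $Cr\int_{Q_5}\Delta u\leq Cr$.
\end{proof}

\begin{Lemma}\label{lem:polynomial}
There is $c_1=c_1(k)\in(0,1/4)$ such that every real polynomial $\pi$ of degree less than $k$ has the following properties on a compact interval $J$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $|\pi|\geq\frac12\max_J|\pi|$ on a subinterval of length $c_1|J|$.
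\item If $J$ is divided into $2^\ell$ equal intervals $I$, then all but at most $25k^2$ of them satisfy
\[
\max_I|\pi|\leq\tfrac98\min_I|\pi|,\qquad\max_J|\pi|\leq2^{k(\ell+1)}\min_I|\pi|.
\]
\item If $\pi(0)=0$, then $\{s\in[c_1,1]:|\pi(s)|\notin(\frac18,9)\}$ has measure at least $c_1$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Part (i) follows from $|J|\max_J|\pi'|\leq C(k)\max_J|\pi|$. For (ii), we may assume $\pi\not\equiv0$. Discard the intervals at distance less than $10k|I|$ from a complex root of $\pi$. If $I$ remains and $s\in I$,    then factorization gives $|\pi(s')|\leq(1+\frac1{10k})^k|\pi(s)|$ for $s'\in I$, and $|\pi(s')|\leq(1+2^\ell)^k|\pi(s)|$ for $s'\in J$.

For (iii), apply (ii) with a fixed $\ell$ such that $2^\ell\geq50k^2$. If $\max_{[0,1]}|\pi|$ exceeds a constant depending on $k$, then $|\pi|\geq9$ on half of $[0,1]$. Otherwise, the derivative bound gives $|\pi|\leq\frac18$ on $[0,2c_1]$ for small $c_1$.
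\end{proof}

We will obtain Theorem~\ref{thm:sard} by approximation from the following estimate at a single scale.

\begin{Proposition}\label{prop:smooth}
Given $k\geq2$, $\Lambda\geq1$ and $\varepsilon>0$, there are $r_0,C>0$, depending only on $n,k,\Lambda,\varepsilon$, for which the following holds when $0<r<r_0$. Let $u\in C^\infty(\R^n)$ satisfy $D^2u>0$ and $|Du|\leq1$, let $\|P\|_{C^k(B_2)}\leq\Lambda$, and suppose that
\begin{equation}\label{eq:sublevel-r}
|\{x\in Q_2:|P(Du)|\leq\delta\}|\leq\Lambda\delta\qquad\text{for all }\delta\geq r.
\end{equation}
Then the set $A=\{x\in Q_1:\inf_{B_r(x)}|P(Du)|<r\}$ satisfies $|A|\leq Cr^{\frac k{k+1}-\varepsilon}$.
\end{Proposition}

Until this proposition is proved, its hypotheses are in force and $c,C$ depend only on $n,k,\Lambda,\varepsilon$. We use the parameters
\begin{equation}\label{eq:parameters}
\eta=r^{\frac1{k+1}},\qquad L=\lceil\log_2(1/r)\rceil,\qquad N=4L,\qquad\rho=L^2\eta^k.
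\end{equation}
Note that $\eta^k=r/\eta\geq r$. By Taylor's formula, $P$ differs from a polynomial of degree less than $k$ by at most $C_1\eta^k$ on any segment in $B_2$ of length at most $\eta$. Here $C_1=C_1(n,k,\Lambda)\geq1$.

\subsection{Gradient images of lines}\label{sec:lines}

For $z\in\R^{n-1}$ and $\sigma\in[-1,1]$, define the partial Legendre transform
\[
W(z,\sigma)=\min_{|t|\leq2}\bigl(u(z,t)-\sigma t\bigr).
\]
The minimizer $t(z,\sigma)$ is unique, continuous, and nondecreasing in $\sigma$. The function $W$ is $C^1$, and it is convex and $1$-Lipschitz in $z$. Its derivatives are $W_\sigma=-t(z,\sigma)$ and $D_zW=D_zu(z,t(z,\sigma))$. Put
\[
Y(z,\sigma)=(D_zW(z,\sigma),\sigma)\in B_2,\qquad\phi=P(Y).
\]
Then
\begin{equation}\label{eq:curve}
Y(z,u_t(z,t))=Du(z,t)\qquad\text{for }|t|\leq2.
\end{equation}
Thus $Y(z,\cdot)$ is the gradient image of a vertical segment, prolonged at both ends parallel to $e_n$. Since $|\partial_tDu|^2\leq u_{tt}\Delta u$, a change of variables gives
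\begin{equation}\label{eq:energy}
\int_{-1}^1|Y_\sigma|^2\,\ud\sigma\leq m(z):=2+\int_{-2}^2\Delta u(z,t)\,\ud t,\qquad\int_{Q'}m\,\ud z\leq C.
\end{equation}
In particular, the length of $Y(z,\cdot)$ is at most $m(z)$.

For $j\geq0$, let $\mathcal D_j$ be the family of closed dyadic subintervals of $[-1,1]$ of length $2^{-j}$. Let $W_j(z,\cdot)$ be the piecewise affine interpolant of $W(z,\cdot)$ at their endpoints, and set
\[
Y_j=(D_zW_j,\sigma),\qquad\phi_j=P(Y_j).
\]
Then $Y_j(z,\cdot)$ is a polygon inscribed in $Y(z,\cdot)$. Each $W_j(\cdot,\sigma)$ is a convex combination of two functions $W(\cdot,a)$ and $W(\cdot,b)$, so it is convex and $1$-Lipschitz.

To $J=[a,b]\in\mathcal D_j$, $j<N$, we attach the following functions of $z$:
\begin{gather*}
\tau_J=t(z,b)-t(z,a),\qquad\beta_J=\max_J|\phi_{j+1}-\phi_j|,\\
\delta_J=\max_J\max\{|\phi|,|\phi_j|,|\phi_{j+1}|,\dots,|\phi_N|\}.
\end{gather*}
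Note that $\delta_{J'}\leq\delta_J$ if $J'\subset J$. On $J$, the functions $W_j$ and $W_{j+1}$ agree at $a$ and have slopes in $[-t(z,b),-t(z,a)]$. Hence
\begin{equation}\label{eq:W-close}
|W_{j+1}-W_j|\leq2^{-j}\tau_J\qquad\text{on }J.
\end{equation}
We call $J$ \emph{exceptional} for $z$ if
\begin{equation}\label{eq:exceptional}
\operatorname{diam}Y(z,J)>\eta\qquad\text{or}\qquad\beta_J>L^{-2}\delta_J+12C_1\eta^k.
\end{equation}
Let $X(z)$ be the number of exceptional intervals in $\mathcal D_0\cup\dots\cup\mathcal D_{N-1}$.

\begin{Lemma}\label{lem:exceptional}
We have $\int_{Q'}X\,\ud z\leq CL/\eta$.
\end{Lemma}

\begin{proof}
Each $\mathcal D_j$ has at most $m(z)/\eta$ intervals with $\operatorname{diam}Y(z,J)>\eta$. By \eqref{eq:energy}, these contribute at most $CL/\eta$.

Any other exceptional interval has $\eta^k\leq\beta_J/2\leq\delta_J\leq\Lambda$. Fix $j<N$ and a dyadic $\delta\in[r,2\Lambda]$, and consider those in $\mathcal D_j$ with $\delta/2<\delta_J\leq\delta$.

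First suppose that $\tau_J>\delta$. By \eqref{eq:curve}, $|P(Du(z,t))|\leq\delta$ for $t\in(t(z,a),t(z,b))$, and these $t$-intervals are disjoint for different $J\in\mathcal D_j$. The number of such $J$ is therefore at most
\[
\delta^{-1}|\{t\in(-2,2):|P(Du(z,t))|\leq\delta\}|.
\]
By \eqref{eq:sublevel-r}, the integral of this number over $Q'$ is at most $\Lambda$.

Now suppose that $\tau_J\leq\delta$. On each half of $J$, both $Y_j$ and $Y_{j+1}$ parametrize segments of length at most $\eta$ affinely. So on each half, $\phi_{j+1}-\phi_j$ is within $2C_1\eta^k$ of a polynomial of degree less than $k$. Lemma~\ref{lem:polynomial}(i) and \eqref{eq:exceptional} give a subinterval of $J$ of length $c_12^{-j-1}$ on which
\[
|\phi_{j+1}-\phi_j|\geq\frac{\beta_J}2-3C_1\eta^k\geq\frac{\beta_J}4\geq\frac\delta{8L^2}.
\]
By \eqref{eq:W-close}, for $\sigma$ in this subinterval the point $(z,\sigma)$ lies in
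\[
E=\Bigl\{|W_{j+1}-W_j|\leq2^{-j}\delta,\ \ |\phi_j|\leq\delta,\ \ |\phi_{j+1}-\phi_j|\geq\frac\delta{8L^2}\Bigr\}\subset Q'\times[-1,1].
\]
For each $\sigma$, apply Lemma~\ref{lem:crossing} to $W_j(\cdot,\sigma)$, $W_{j+1}(\cdot,\sigma)$ and $p=P(\cdot,\sigma)$. This gives $|E|\leq CL^42^{-j}$. The integral over $Q'$ of the number of such $J$ is thus at most $C2^j|E|\leq CL^4$.

There are at most $CL^2$ pairs $(j,\delta)$, and $L^6\leq CL/\eta$. The lemma follows.
\end{proof}

We call a closed interval $I\subset[-1,1]$ \emph{oscillating} for $z$ if
\[
\max_I|\phi(z,\cdot)|\geq\rho\qquad\text{and}\qquad\min_I|\phi(z,\cdot)|\leq\tfrac34\max_I|\phi(z,\cdot)|.
\]
An interval that contains an oscillating interval is itself oscillating. Let $\mathcal N_j(z)$ be the number of oscillating intervals in $\mathcal D_j$.

\begin{Lemma}\label{lem:oscillating}
If $r_0$ is small and $m(z)\leq1/r$, then
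\[
\sum_{j\geq0}\mathcal N_j(z)\leq Cr^{-\varepsilon/2}\bigl(1+X(z)\bigr).
\]
\end{Lemma}

\begin{proof}
By \eqref{eq:energy} and the Cauchy--Schwarz inequality, $\operatorname{diam}Y(z,I)\leq r^{3/2}$ for $I\in\mathcal D_N$. Therefore $|\phi-\phi_N|\leq Cr^{3/2}$, and $\mathcal N_j=0$ for $j\geq N$.

Fix an integer $\ell=\ell(k,\varepsilon)$ with $(25k^2)^{4/\ell}\leq2^{\varepsilon/4}$. Let $J\in\mathcal D_j$, $j<N$, be oscillating, and suppose that no dyadic subinterval of $J$, including $J$ itself, is exceptional. Since $\delta_J\geq\rho=L^2\eta^k$, the failure of \eqref{eq:exceptional} gives
\[
|\phi_{i+1}-\phi_i|\leq(1+12C_1)L^{-2}\delta_J\quad\text{on }J,\qquad j\leq i<N.
\]
Moreover, $Y_j(z,J)$ is a segment of length at most $\eta$, so $\phi_j$ is within $C_1\eta^k$ of a polynomial $\pi$ of degree less than $k$ on $J$. Summing at most $4L$ increments, we see that each of $\phi,\phi_j,\dots,\phi_N$ is within $C\delta_J/L$ of $\pi$ on $J$. For small $r_0$, it follows that $\max_J|\pi|\geq\delta_J/2$ and
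\[
\max_J|\phi-\pi|\leq\tfrac1{20}\,2^{-k(\ell+1)}\max_J|\pi|.
\]
Let $I\subset J$ be an interval of $\mathcal D_{j+\ell}$ that satisfies the two inequalities in Lemma~\ref{lem:polynomial}(ii). Then
\[
\frac{\min_I|\phi|}{\max_I|\phi|}\geq\frac{19/20}{9/8+1/20}>\frac34.
\]
So $J$ contains at most $25k^2$ oscillating intervals of $\mathcal D_{j+\ell}$.

At most $X(z)$ intervals of $\mathcal D_j$ contain an exceptional interval. Hence
\[
\mathcal N_{j+\ell}\leq25k^2\mathcal N_j+2^\ell X\qquad\text{for all }j\geq0.
\]
Since $\mathcal N_j\leq2^\ell$ for $j<\ell$, iteration gives
\[
\mathcal N_j\leq C(25k^2)^{N/\ell}(1+X)\leq Cr^{-\varepsilon/4}(1+X)\qquad\text{for }j<N.
\]
Summing over $j<N=4L$ proves the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sard}}

\begin{proof}[\textbf{Proof of Proposition~\ref{prop:smooth}}]
Set $R=2\sqrt n\,r/c_1$, which is less than $1$ for small $r_0$. For $x\in Q_1$ and $1\leq i\leq n$, let $S_i(x)$ be the segment $[x-Re_i,x+Re_i]$. We divide $A$ into four sets:
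\begin{align*}
A_1&=\{x\in A:|P(Du(x))|<2\rho\},\\
A_2&=\Bigl\{x\in A:\sup_{B_r(x)}|Du-Du(x)|>\eta\Bigr\},\\
A_3&=\Bigl\{x\in A\setminus A_1:\min_{S_i(x)}|P(Du)|\leq\tfrac12\max_{S_i(x)}|P(Du)|\text{ for some }i\Bigr\},\\
A_4&=A\setminus(A_1\cup A_2\cup A_3).
\end{align*}
By \eqref{eq:sublevel-r} and Lemma~\ref{lem:bv},
\begin{equation}\label{eq:A12}
|A_1|+|A_2|\leq C\rho+Cr/\eta\leq CL^2r^{\frac k{k+1}}.
\end{equation}

\smallskip
\noindent\emph{The set $A_3$.} After permuting coordinates, it suffices to treat the points for which $i=n$. Let $x$ be such a point on the vertical line over $z$, and let $I=u_t(S_n(x))$. By \eqref{eq:curve}, $M:=\max_I|\phi|\geq2\rho$ and $\min_I|\phi|\leq M/2$.

Cover $I$ by two adjacent dyadic intervals of equal length less than $2|I|$. At least one of them meets $I$ and is oscillating. Indeed, suppose that the one containing a maximum point is not oscillating. Then $|\phi|>\frac34M$ on it, and in particular at the common endpoint. The other interval then contains a minimum point, and it is oscillating because $\frac12<\frac9{16}$.

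Choose a maximal family of such points $x$ on this line with mutual distances greater than $2R$. Their intervals $I$ are disjoint, and a dyadic interval $J$ meets at most four disjoint intervals longer than $|J|/2$. So the points under consideration occupy a length at most $16R\sum_j\mathcal N_j(z)$ on the line. By \eqref{eq:energy}, the set $\{z\in Q':m(z)>1/r\}$ has measure at most $Cr$. For the other lines we use Lemmas~\ref{lem:exceptional} and~\ref{lem:oscillating}. This gives
\begin{equation}\label{eq:A3}
|A_3|\leq Cr+Cr^{1-\varepsilon/2}L/\eta\leq Cr^{\frac k{k+1}-\varepsilon}.
\end{equation}

\smallskip
\noindent\emph{The set $A_4$.} Let $x=(z,t)\in A_4$ and $y=Du(x)$. There is $x_0\in B_r(x)$ such that $y_0=Du(x_0)$ satisfies $|P(y_0)|<r$, and then $cr\leq|y-y_0|\leq\eta$. Choose dyadic numbers $\delta$ and $d$ with
\[
\delta\leq|P(y)|<2\delta,\qquad d\leq|y-y_0|<2d.
\]
Then $\delta>\rho$, and $d$ takes at most $CL$ values. After a permutation and a reflection of the coordinates, we may assume that $(y-y_0)\cdot e_n\geq d/\sqrt n$. Let $A_{\delta,d}$ be the set of $x\in A_4$ for which some $x_0$ has these properties. We will show that
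\begin{equation}\label{eq:Add}
|A_{\delta,d}|\leq Cr^2/\delta.
\end{equation}

Let $u^*$ be the Legendre transform of $u$. It is lower semicontinuous, and it equals $+\infty$ outside $\overline{B_1}$. Define
\[
G(z,\sigma)=\sup\bigl\{z\cdot\zeta-u^*(\zeta,\sigma):\zeta\in\R^{n-1},\ |\zeta|\leq1,\ |P(\zeta,\sigma)|\notin(\delta/4,8\delta)\bigr\}.
\]
Young's inequality gives $G\leq W$. For each $\sigma$, the function $G(\cdot,\sigma)$ is either identically $-\infty$, or convex and $1$-Lipschitz. In the second case the supremum is attained, so $|P(D_zG,\sigma)|\notin(\delta/4,8\delta)$ for almost every $z$. Apply Lemma~\ref{lem:crossing} to $W(\cdot,\sigma)$ and $G(\cdot,\sigma)$, with $4\delta$ in place of $\delta$ and with $\theta=1/16$. It shows that
\[
E=\{(z,\sigma)\in Q'\times[-1,1]:W-G\leq2rd,\ \ \delta/2\leq|\phi|\leq4\delta\}
\]
satisfies
\begin{equation}\label{eq:E}
|E|\leq Crd/\delta.
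\end{equation}

We claim that each $x=(z,t)\in A_{\delta,d}$ satisfies
\begin{equation}\label{eq:claim}
|\{\sigma\in u_t(S_n(x)):(z,\sigma)\in E\}|\geq c_1d/\sqrt n.
\end{equation}
To see this, put $y_s=y_0+s(y-y_0)$ and $\sigma_s=y_s\cdot e_n$ for $s\in[0,1]$. Let $l_0$ be the tangent plane of $u$ at $x_0$. Then $u\geq l_0$ and
\[
u(x)-l_0(x)\leq(y-y_0)\cdot(x-x_0)\leq2rd.
\]
Convexity along $S_n(x)$ gives
\[
u_t(x-Re_n)-\sigma_0\leq\frac{2rd}R=\frac{c_1d}{\sqrt n}\leq\sigma_{c_1}-\sigma_0.
\]
Thus $\sigma_s\in u_t(S_n(x))$ for $s\in[c_1,1]$. Since $x\notin A_3$, it follows from \eqref{eq:curve} that $\delta/2\leq|\phi(z,\sigma_s)|\leq4\delta$ for these $s$.

Next, $P(y_s)$ is within $C\eta^k\leq CL^{-2}\delta\leq\delta/8$ of a polynomial in $s$ of degree less than $k$ that vanishes at $0$. By Lemma~\ref{lem:polynomial}(iii), $|P(y_s)|\notin(\delta/4,8\delta)$ for all $s$ in a subset of $[c_1,1]$ of measure at least $c_1$. For such $s$, the point $y_s$ is admissible in the definition of $G(z,\sigma_s)$. Using the convexity of $u^*$, we find
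\begin{align*}
G(z,\sigma_s)&\geq x\cdot y_s-u^*(y_s)-\sigma_st\geq(1-s)l_0(x)+su(x)-\sigma_st\\
&\geq u(x)-\sigma_st-2rd\geq W(z,\sigma_s)-2rd.
\end{align*}
Hence $(z,\sigma_s)\in E$, which proves \eqref{eq:claim}.

On each vertical line, take a maximal family of points of $A_{\delta,d}$ with mutual distances greater than $2R$. The corresponding intervals $u_t(S_n(x))$ are disjoint, so \eqref{eq:claim} yields $|A_{\delta,d}|\leq CR|E|/d$. With \eqref{eq:E}, this is \eqref{eq:Add}. Summing over $d$ and over $\delta>\rho$, we obtain
\[
|A_4|\leq CLr^2/\rho\leq Cr.
\]
Combining this with \eqref{eq:A12} and \eqref{eq:A3} finishes the proof.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:sard}}]
After covering $F$ by finitely many small cubes and rescaling, we may assume that $F\subset Q_{1/2}$ and $\overline{Q_3}\subset U$. Replace $u$ by the supremum of its supporting affine functions at points of $Q_3$. After multiplying $u$ by a constant and rescaling the argument of $P$ accordingly, we may assume that $u$ is convex and $1$-Lipschitz on $\R^n$. It suffices to consider small $r$.

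Let $\chi_\nu$ be a standard mollifier, and set
\[
u_\nu=(1-\nu)\,u*\chi_\nu+\nu\sqrt{1+|x|^2}.
\]
Then $D^2u_\nu>0$ and $|Du_\nu|\leq1$. As $\nu\to0$, $u_\nu\to u$ locally uniformly and $Du_\nu\to Du$ almost everywhere. Thus \eqref{eq:sublevel} gives
\[
\limsup_{\nu\to0}|\{x\in Q_2:|P(Du_\nu)|\leq\delta\}|\leq C'\delta\qquad\text{for each }\delta>0.
\]
For fixed $r$, we use this for the finitely many dyadic $\delta\in[r,1]$. It follows that $u_\nu$ satisfies \eqref{eq:sublevel-r} for all small $\nu$, with $\Lambda$ independent of $r$ and $\nu$. Let $A^\nu$ be the set in Proposition~\ref{prop:smooth} for $u_\nu$.

Let $x_0\in F$, and choose $y_0\in\partial u(x_0)$ with $P(y_0)=0$. The minimum point $x_\nu$ of $u_\nu(x)-y_0\cdot x+|x-x_0|^2$ tends to $x_0$, and $Du_\nu(x_\nu)=y_0-2(x_\nu-x_0)\to y_0$. Hence every point of $F+B_r$ belongs to $A^\nu$ for all small $\nu$. By Fatou's lemma,
\[
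|F+B_r|\leq\liminf_{\nu\to0}|A^\nu|\leq Cr^{\frac k{k+1}-\varepsilon}.
\]
Finally, $Z$ is relatively closed in $U$, so it is a countable union of compact sets. This gives the bound on $\dimH Z$.
\end{proof}

\section{The singular set of optimal maps}\label{sec:transport}

\subsection{Preliminaries on strict convexity}

We use the following published results. Here $w$ is a convex function on a bounded convex domain $S$.

\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} The set where $w$ is not differentiable is countably $(n-1)$-rectifiable \cite{AAC}.
\item\label{R2} If $\mathscr M_w\geq c\,\ud x$ with $c>0$, then $\mathcal H^{n-1}$-almost every point of $S$ has a supporting plane that touches the graph of $w$ only at that point (Mooney \cite[Theorem~1.1]{Mooney}).
\item\label{R3} If $c\,\ud x\leq\mathscr M_w\leq C\,\ud x$ and $w$ has affine boundary values, then $w$ is strictly convex and $C^{1,\alpha}_{\mathrm{loc}}$ in $S$. If, in addition, the density of $\mathscr M_w$ is $C^\beta$ with $0<\beta<1$, then $w\in C^{2,\beta}_{\mathrm{loc}}(S)$ (Caffarelli \cite{Caf90a,Caf90b,Caf91}).
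\item\label{R4} Consider optimal transport between densities that lie between positive constants on bounded open sets with negligible boundaries. If the target is convex, then the potential is strictly convex and $C^1$ in the source (Caffarelli \cite{Caf92}).
\end{enumerate}

Assume \eqref{eq:densities}. The potential $u$ is finite almost everywhere in $\Omega$, and so it is locally Lipschitz there. Let $\Sigma_1\subset\Omega$ be the set where $u$ is not differentiable. Let $\Sigma_2\subset\Omega\setminus\Sigma_1$ be the set where the tangent plane touches the graph at more than one point. Define
\[
Z^*=\{x\in\Omega:\partial u(x)\cap\partial\Omega^*\neq\emptyset\}.
\]
The following reduction is standard; compare \cite{FK}.

\begin{Lemma}\label{lem:reduction}
We have $\Sigma\subset\Sigma_1\cup\Sigma_2\cup Z^*$ and $\dimH(\Sigma_1\cup\Sigma_2)\leq n-1$.
\end{Lemma}

\begin{proof}
The vectors that are subgradients of $u$ at two distinct points form a null set. Hence
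\begin{equation}\label{eq:mass}
\int_Ef\,\ud x=\int_{\partial u(E)}g\,\ud y\qquad\text{for every compact }E\subset\Omega.
\end{equation}
By \eqref{eq:densities}, $\mathscr M_u\geq c\,\ud x$ on each ball compactly contained in $\Omega$. The second assertion now follows from \ref{R1} and \ref{R2}.

Let $x_0\in\Omega\setminus(\Sigma_1\cup\Sigma_2\cup Z^*)$. The map $\partial u$ is continuous at $x_0$, and $Du\in\Omega^*$ almost everywhere in $\Omega$. So $Du(x_0)\in\overline{\Omega^*}\setminus\partial\Omega^*=\Omega^*$, and $\partial u(B)\Subset\Omega^*$ for a small ball $B$ centered at $x_0$. By \eqref{eq:mass}, $c\,\ud x\leq\mathscr M_u\leq C\,\ud x$ in $B$. Since $x_0\notin\Sigma_2$, the section
\[
\{x:u(x)<u(x_0)+Du(x_0)\cdot(x-x_0)+h\}
\]
is compactly contained in $B$ for small $h>0$. By \ref{R3}, $Du$ is continuous and injective on this section. Invariance of domain shows that $x_0$ is regular.
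\end{proof}

\subsection{Proof of Theorem~\ref{thm:transport}}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:transport}}]
The case $k=\infty$ follows from the finite cases, so let $k<\infty$. Fix a ball $U\Subset\Omega$, and choose $M$ with $\partial u(U)\subset B_M$. For any continuous $P$, the push-forward condition gives
\begin{equation}\label{eq:push}
|\{x\in U:|P(Du)|\leq\delta\}|\leq\|1/f\|_{L^\infty(U)}\int_{B_M\cap\{|P|\leq\delta\}}g\,\ud y.
\end{equation}

In case (b), take $P=g$. Then $P=0$ on $\partial\Omega^*$, and the integral in \eqref{eq:push} is at most $|B_M|\delta$.

In case (a), cover $\partial\Omega^*$ by countably many rotated graphs $\{y_n=\gamma(y')\}$ with $\gamma\in C^k(\R^{n-1})$. For each of them take $P=y_n-\gamma(y')$. The integral in \eqref{eq:push} is at most $C\delta$, because $g$ is bounded on $B_M$.

In both cases, Theorem~\ref{thm:sard} gives $\dimH(Z^*\cap U)\leq n-1+\frac1{k+1}$. The bound for $\dimH\Sigma$ follows from Lemma~\ref{lem:reduction}.

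Under the additional hypotheses of the last assertion, $v(y)=\sup_{x\in\Omega}(x\cdot y-u(x))$ is a potential for the transport from $g$ to $f$. By \ref{R4}, $v$ is strictly convex and $C^1$ in $\Omega^*$. Let $x\in\Omega\setminus Z^*$. The convex set $\partial u(x)$ meets $\overline{\Omega^*}$ and misses $\partial\Omega^*$, so it lies in $\Omega^*$. Since $v$ is affine on this set, it is a single point $y$, and $\partial v(y)=\{x\}$. Thus $x\notin\Sigma_1\cup\Sigma_2$, and we conclude that $\Sigma\subset Z^*$. Finitely many graphs now cover $\partial\Omega^*$, so the volume estimate in Theorem~\ref{thm:sard} applies to every compact subset of $\Sigma$.
\end{proof}

\begin{Remark}\label{rem:sharp}
\upshape
Let $f$ be uniform on a ball, and let $g$ be uniform on two balls with disjoint closures. The regular set splits into two nonempty open sets, according to the ball into which they are mapped. So $\Sigma$ disconnects $\Omega$, and $\dimH\Sigma\geq n-1$.

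For case (b) with finite $k$, take a symmetric Cantor set of measure zero in $\R$ whose $j$th generation has $2^j$ gaps of length $\ell_j=2^{-j}(j+1)^{-2}$. Fix a nonzero $\varphi\geq0$ in $C_c^\infty(0,1)$. Define
\[
g_1(s)=c\,(j+1)^{-1}\ell_j^{\,k}\,\varphi\bigl((s-a)/\ell_j\bigr)
\]
on each gap $(a,a+\ell_j)$, and $g_1=0$ elsewhere, with $c$ chosen so that $\int g_1=1$. These bumps have disjoint supports and their $C^k$ norms tend to zero, so $g_1\in C^k(\R)$.

The distribution function of $g_1$ maps the Cantor set onto a symmetric Cantor set $F\subset[0,1]$ whose $2^j$ intervals of generation $j$ have length $2^{-(k+1)j+o(j)}$. Thus $\dimH F=\frac1{k+1}$. The monotone map from the uniform density on $(0,1)$ to $g_1$ jumps at the endpoints of the gaps of $F$, and these are dense in $F$. Now multiply both densities by the same smooth, compactly supported density in the other $n-1$ variables. The optimal map is the identity in those variables, and so $\dimH\Sigma\geq n-1+\frac1{k+1}$.

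If $\ell_j^{\,k}$ is replaced by $\ell_j^{\,j}$, then $g$ is smooth and $F$ is still uncountable. Hence in case (b) the measure $\mathcal H^{n-1}$ need not be $\sigma$-finite on $\Sigma$, even for $k=\infty$.
\end{Remark}

\section{Equations with vanishing right-hand side}\label{sec:degenerate}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:degenerate}}]
For (i), we may assume that $k<\infty$ and that $F\subset B'\Subset B\Subset D$ for two balls $B'$ and $B$. Let
\[
u(x)=\max_{y\in\overline B}\bigl(x\cdot y-v(y)\bigr).
\]
Choose $P\in C^k(\R^n)$ with $P=g$ in $B'$, $P\geq g$ in $B$, and $P\geq1$ on $\partial B$. If $u$ is differentiable at $x$, then the maximum is attained at $Du(x)$. If also $|P(Du(x))|\leq\delta<1$, then this is an interior maximum, so $x\in\partial v(B\cap\{g\leq\delta\})$. The latter set has measure at most $|B|\delta$. Thus \eqref{eq:sublevel} holds with $U=\R^n$. Since $\partial v(F)$ is a compact subset of $Z$, Theorem~\ref{thm:sard} gives (i).

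For (ii), note that $\partial K$ is covered by finitely many pieces of the following form, up to rotation: the lower boundary of $K$ over the interior $\Omega$ of its projection to $\R^n$. Such a piece is the graph of a convex function $u$, whose Legendre transform is $v(y)=\mathbf h_K(y,-1)\geq0$. In these coordinates, the equation for $S_K$ reads
\[
\mathscr M_v=\widetilde g\,v^{p-1}\,\ud y,\qquad\widetilde g(y)=(1+|y|^2)^{-\frac{n+p+1}2}\,g\Bigl(\frac{(y,-1)}{\sqrt{1+|y|^2}}\Bigr);
\]
see \cite{CW}. Thus $Du$ pushes Lebesgue measure on $\Omega$ forward to $\widetilde g\,v^{p-1}\,\ud y$. After both measures are divided by $|\Omega|$, condition \eqref{eq:densities} holds with $\Omega^*=\{\widetilde g\,v^{p-1}>0\}$.

Let $x\in Z^*\setminus(\Sigma_1\cup\Sigma_2)$ and $y=Du(x)$. Then $\widetilde g(y)=0$ or $v(y)=0$. In the second case, the supporting hyperplane of $K$ at $(x,u(x))$ passes through $0\in K$. Since $x\notin\Sigma_2$, this forces $x=0$. Lemma~\ref{lem:reduction} therefore gives
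\[
\Sigma\subset\Sigma_1\cup\Sigma_2\cup\partial v(\{\widetilde g=0\})\cup\{0\},
\]
and $\dimH\Sigma\leq n-1$ by (i). Near a regular point, $u$ is a strictly convex $C^{1,\alpha}$ solution of
\[
\det D^2u=\frac1{\widetilde g(Du)\,(x\cdot Du-u)^{p-1}},
\]
and the denominator is positive. By \ref{R3} and Schauder estimates, $u$ is smooth there with $D^2u>0$. Since $u$ is locally Lipschitz, its graph over $\Sigma$ has dimension at most $n-1$. This proves (ii).
\end{proof}

\end{document}
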